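\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sP}{\mathsf P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
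\newcommand{\Span}{\operatorname{span}}

\title{KAM tori for nonlinear wave equations\\ without spectral asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a self-adjoint operator whose form domain is an algebra of bounded functions. We construct Cantor families of small invariant tori, of any finite dimension, for
\[
 u_{tt}+Au+\kappa(x)f(u)=0,\qquad f(u)=u^3+O(u^5),
\]
under nonresonance and twist conditions. The only assumption on the distribution of the spectrum is that $A$ has $O(\mu)$ eigenvalues below $\mu^2$. We use no asymptotic formula, spectral gap, multiplicity bound or estimate on individual eigenfunctions. The result applies to a string with an arbitrary mass measure of full support, a bounded measurable tension and a potential in $H^{-1}$, for almost every mass parameter and generic $\kappa$. In this generality the singular sites of the linearized operator need not be separated. We replace them by resonant pairs of sites, defined through a Hilbert--Schmidt norm, and show that for most frequencies every chain of such pairs is planar and hence short.
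\end{abstract}

\medskip
\noindent\textbf{Keywords.} Nonlinear wave equation; KAM tori; rough media; Krein string; Weyl bound; multiscale analysis.

\medskip
\noindent\textbf{2020 Mathematics Subject Classification.} 37K55, 35L71, 35B15, 34L15.

\tableofcontents

\section{Introduction}

This paper concerns the nonlinear string
\begin{equation}\label{eq:string}
 \varrho\,u_{tt}-(a\,u_x)_x+Vu+\varrho\bigl(mu+\kappa(x)f(u)\bigr)=0,\qquad 0<x<\pi,
\end{equation}
with fixed ends. Here $\varrho$ is a finite Borel measure of full support on $(0,\pi)$. The tension $a>0$ satisfies $a,a^{-1}\in L^\infty$, the potential $V\in H^{-1}$ is real, $m\in\R$, and $\kappa\in L^\infty(\varrho)$ is real. The function $f$ is odd and real analytic near zero, with $f(u)=u^3+O(u^5)$.

Equation \eqref{eq:string} models a one-dimensional medium with structure at all scales. The density and the tension may be nowhere continuous, and the mass may be singular or purely atomic. High-frequency waves in such a medium do not resemble free waves. Already for H\"older densities, eigenfunctions can concentrate exponentially near a point \cite{CZ}.

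The KAM theory of wave equations relies on precise knowledge of the high spectrum. The results of Kuksin \cite{Kuksin}, Wayne \cite{Wayne}, P\"oschel \cite{Poschel,PoschelWave} and Yuan \cite{Yuan} use frequencies of the form $\mu_n=n+c+O(n^{-\eta})$. The weaker hypothesis proposed in \cite{LiXu} still prescribes the leading term. The method of Craig--Wayne \cite{CW} and Bourgain \cite{Bourgain98,Bourgain05}, developed further by Berti and Bolle \cite{BB12,BB20}, allows large multiplicities. It needs a separation property of the singular sites, which is derived from an explicit description of the eigenvalues; a recent instance is the disk \cite{Dong}. Periodic solutions of nonhomogeneous strings were constructed in \cite{BaldiBerti,CLY}, for coefficients regular enough to yield Sturm--Liouville asymptotics.

Our starting point is the work of Dong, Jian and Yuan \cite{DJY,DJYNLS}. They reach the case in which $\varrho$ and $a$ are constant and $V$ is white noise. This potential is a distribution, but its frequencies still satisfy $\mu_n=n+O(n^{-\eta})$, and their proof depends on this fact. It leaves open whether KAM tori survive in a medium so disordered that no such formula holds. We show that they do.

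Let $\cH=L^2(\mathcal X,\varrho)$ for a finite measure space, and let $A$ be a real self-adjoint operator on $\cH$, bounded below, with form domain $\cV$. We assume the following.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item $\cV$ embeds in $L^\infty$, and $\|uv\|_\cV\le C\|u\|_\cV\|v\|_\cV$.
\item $A$ has compact resolvent, and its eigenvalues, counted with multiplicity, satisfy $\#\{n:\lambda_n\le\mu^2\}\le C\mu$ for $\mu\ge1$.
\end{enumerate}
Choose real orthonormal eigenfunctions $\phi_n$, and put $\mu_n=\sqrt{\lambda_n}$ when $\lambda_n>0$. Fix a set $J=\{j_1,\dots,j_b\}$ of positive modes and write $\mu_J=(\mu_{j_1},\dots,\mu_{j_b})$. We impose two conditions on $J$.
\begin{enumerate}
\item[(NR)] Zero is not an eigenvalue. There are $\gamma_0,\tau>0$ such that
\[
 \Bigl|k\cdot\mu_J+\sum_n l_n\mu_n\Bigr|\ge\gamma_0\Bigl(|k|+\sum_n|l_n|\mu_n\Bigr)^{-\tau}
\]
for all $k\in\Z^b\setminus\{0\}$ and all integer sequences $l$, supported on the positive modes outside $J$, with $\sum|l_n|\le2$.
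\item[(TW)] The matrix $G_{ac}=(2-\delta_{ac})\int\kappa\,\phi_{j_a}^2\phi_{j_c}^2\dd\varrho$ is invertible.
\end{enumerate}
Put $A_J=\frac34\diag(\mu_J)^{-1}G\diag(\mu_J)^{-1}$.

\begin{theorem}[KAM tori under a Weyl bound]\label{thm:main}
Assume \textup{(A1)}, \textup{(A2)}, \textup{(NR)} and \textup{(TW)}. There are $\beta,\nu_0,C>0$ with the following property. For $0<\nu<\nu_0$ there is a Cantor set $\Pi_\nu^*\subset\Pi_\nu=[\nu,2\nu]^b$ with
\[
 |\Pi_\nu\setminus\Pi_\nu^*|\le C\nu^\beta|\Pi_\nu|,
\]
such that for each $\xi\in\Pi_\nu^*$ the equation
\begin{equation}\label{eq:NLW}
 u_{tt}+Au+\kappa f(u)=0
\end{equation}
has an invariant $b$-torus in $\cV\times\cH$. Its trajectories are $u(t)=\mathcal U(\theta+\omega t)$, $\theta\in\T^b$, where $\omega=\mu_J+A_J\xi$ is Diophantine and
\[
 \mathcal U(\theta)=\sum_{a=1}^b\sqrt{2\xi_a/\mu_{j_a}}\cos\theta_a\,\phi_{j_a}+\sum_{k\in\Z^b}\mathcal R_k\cos(k\cdot\theta),\qquad
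 \sum_k e^{|k|^{1/4}}\|\mathcal R_k\|_{\operatorname{Dom}A}\le C\nu.
\]
\end{theorem}

\begin{corollary}[Arbitrary strings]\label{cor:string}
Fix any $\varrho,a,V$ as in \eqref{eq:string}. For almost every $m\in\R$ and every $\kappa$ in a dense $G_\delta$ subset of $L^\infty(\varrho)$, the conclusion of Theorem~\ref{thm:main} holds for \eqref{eq:string}, for every $f$ and every finite nonempty set $J$ of positive modes.
\end{corollary}

\begin{remark}[The hypotheses]
Condition (A2) allows all frequencies in $[\mu,2\mu]$ to lie in one short interval, or to form any arithmetic pattern. Condition (NR) has a polynomial loss in the normal indices, requires no separation between two normal frequencies, and holds for almost every mass. The corollary is deterministic, so it applies to each realization of a random medium. Conditions (A1) and (A2) also hold on compact metric graphs with coefficients of the same kind, by the proof of Lemma~\ref{lem:string}.
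\end{remark}

\begin{remark}[Comparison and limitations]
White noise on an interval is the sum of a field of zero mean and an independent Gaussian constant, so it satisfies (NR) almost surely. For constant $\kappa\ne0$ it satisfies (TW) almost surely by \cite[Theorem~3.4]{DJYNLS}. Theorem~\ref{thm:main} therefore gives the existence of the tori of \cite{DJY}. In that case \cite{DJY} also proves analyticity and reducibility. Our tori are of Gevrey class, and we prove nothing about their stability. Nor does our method reach the wave equation on general planar domains, which has about $\mu^2$ eigenvalues below $\mu^2$.
\end{remark}

The proof has two parts. The first is new and concerns high energies. The linearized operator acts on sequences indexed by $k\in\Z^b$. A site $k$ is singular in the usual sense when $k\cdot\omega\approx\mu$ lies within $\nu/\mu$ of a normal frequency. Under (A2) such sites can fill a slab of the lattice, so they cannot be separated. We mark instead a \emph{pair} of nearby sites when the Birman--Schwinger operator linking them is not small. Its Hilbert--Schmidt norm can be averaged over both energies, in the spirit of spectral averaging \cite{SW}, and this uses only (A1) and (A2). Each marked pair spans a line. For most $\omega$, three consecutive lines in a suitably shortened chain are coplanar, so the chain lies in a plane. A Diophantine condition on that plane then bounds its length.

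The second part is a multiscale analysis and a Newton scheme. The ideas here are classical: Cartan's estimate as used by Bourgain \cite{Bourgain05}, eigenvalue variation \cite{Bourgain98,BB12}, and the elimination of double resonances \cite{FSW}. We give full proofs, since we have no decay of matrix elements in the spatial index.

Section~2 verifies the hypotheses for strings and introduces the linearized operator. Section~3 treats high energies, and Section~4 contains the multiscale analysis. Section~5 constructs the tori.

\section{Preliminaries}

\subsection{Strings and the energy space}
Write $V=W'$ with $W\in L^2(0,\pi)$. The operator in \eqref{eq:string} is defined in $L^2(\varrho)$ by the form
\[
 \mathfrak a[u]=\int a|u'|^2\dd x-\int W(|u|^2)'\dd x+m\int|u|^2\dd\varrho,\qquad u\in H^1_0(0,\pi).
\]

\begin{lemma}\label{lem:string}
This operator satisfies \textup{(A1)} and \textup{(A2)} with $\cV=H_0^1$, and its eigenvalues are simple. For each $J$, condition \textup{(TW)} holds for an open dense set of $\kappa$, independent of $m$.
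\end{lemma}
\begin{proof}
The embedding $H^1_0\subset C[0,\pi]$ is compact, and $C[0,\pi]$ injects into $L^2(\varrho)$. Hence $\|u\|_\infty\le\eta\|u'\|_2+C_\eta\|u\|_\cH$ for every $\eta>0$. The term containing $W$ is at most $2\|W\|_2\|u'\|_2\|u\|_\infty$. So the form is closed and bounded below, and its norm is equivalent to that of $H_0^1$. This gives (A1).

Choose at most $2N$ points whose complementary open intervals have length at most $\pi/N$ and mass at most $\varrho(0,\pi)/N$. A function in $H_0^1$ vanishing at these points satisfies $\|u\|_\cH^2\le CN^{-2}\|u'\|_2^2$. By min--max, $\lambda_{2N+1}\ge cN^2-C$, which is (A2).

With $p=au'-Wu$, the eigenvalue equation is
\[
 u'=(p+Wu)/a,\qquad \mathrm dp=-Wu'\dd x+(m-\lambda)u\dd\varrho.
\]
The coefficients of this system are finite measures, so Gronwall's inequality gives uniqueness for the initial-value problem. Thus the eigenvalues are simple, and no eigenfunction vanishes on an interval.

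Choose $x_0$ at which no $\phi_{j_a}$ vanishes, and take $\kappa=1_I/\varrho(I)$ with $I$ an open interval shrinking to $x_0$. Then $G_{ac}$ tends to $(2-\delta_{ac})\phi_{j_a}(x_0)^2\phi_{j_c}(x_0)^2$, an invertible matrix. So $\det G$ is a nonzero continuous polynomial in $\kappa$. The eigenfunctions do not depend on $m$.
\end{proof}

\subsection{Nonresonance}
The next lemma is the familiar Vandermonde argument; compare \cite{Bambusi}.

\begin{lemma}\label{lem:mass}
Assume \textup{(A2)}, and let the eigenvalues indexed by $J$ be simple. Then $A+m$ satisfies \textup{(NR)} for almost every $m$ such that $\lambda_{j_a}+m>0$ for all $a$.
\end{lemma}
\begin{proof}
Let $m$ range over a compact interval containing no $-\lambda_n$. Write the combination in (NR) as $\Phi(m)=\sum_i d_i\sqrt{\lambda_i+m}$, with at most $b+2$ terms, and let $S=|k|+\sum|l_n|\mu_n$. With $y_i=(\lambda_i+m)^{-1}$, the derivative $\Phi^{(r)}$ is a nonzero multiple of $\sum_i d_i\sqrt{\lambda_i+m}\,y_i^r$.

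Choose $a$ with $k_a\ne0$. The polynomial $\prod_{i\ne j_a}(y-y_i)$ has bounded coefficients, and its modulus at $y_{j_a}$ is bounded below. Hence $\max_{r\le b+1}|\Phi^{(r)}|\ge c$. Since $\|\Phi\|_{C^{b+2}}\le CS$, the interval splits into $O(S)$ pieces, on each of which one of these derivatives has modulus at least $c/2$. So for small $\eta$ the set $\{|\Phi|<\eta\}$ has measure at most $CS\eta^{1/(b+1)}$. By (A2) there are $O(S^{b+2})$ pairs $(k,l)$ of size at most $S$. Take $\eta=\gamma_0S^{-\tau}$ with $\tau$ large, sum, and let $\gamma_0\to0$.
\end{proof}

As there are countably many $J$, Corollary~\ref{cor:string} follows from these two lemmas and Theorem~\ref{thm:main}. From now on we work under the hypotheses of the theorem, with $\nu$ small. Constants do not depend on $\nu$.

\subsection{The linearized operator}
We use the maximum norm on $\Z^b$ and put $\Lambda_M=\{|k|\le M\}$. The frequency is
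\[
 \omega=\mu_J+\nu\zeta,
\]
where $\zeta$ lies in a fixed bounded neighborhood of $Z=A_J[1,2]^b$. Let $\mathbf e_a$ be the coordinate vectors, and let $\Sigma=\{\pm\mu_n\}$. For real $t$ we have $\|(A-t^2)^{-1}\|\le C/\min(1,\dist(t,\Sigma))$.

\begin{lemma}\label{lem:isolated}
There is $c_0\in(0,1/20)$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $|k|\le\nu^{-c_0}$, then $|\lambda_n-(k\cdot\omega)^2|\ge\nu^{1/2}$, unless $n=j_a$ and $k=\pm\mathbf e_a$. This holds for complex $\zeta$ too.
\item Let $|t|\le\nu^{-2c_0}$ and $0<|q|\le\nu^{-c_0}$. If $t$ and $t+q\cdot\omega$ both lie within $\nu^{1/2}$ of $\Sigma$, then $|q|\le2$ and $|t|\le1+\max_a\mu_{j_a}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $2c_0\tau<1/4$. Replacing $\omega$ by $\mu_J$ changes each divisor by $O(\nu^{1-2c_0})$. By (NR), the resulting divisors exceed $c\nu^{1/4}$, apart from the tangential cancellations that were excluded.
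\end{proof}

We call $\zeta$ \emph{Diophantine} if
\begin{equation}\label{eq:dioph}
 |q\cdot\omega|\ge\nu|q|^{-b-1}\qquad(q\in\Z^b\setminus\{0\}).
\end{equation}
For $|q|\le\nu^{-c_0}$ this follows from (NR). Summing over larger $q$ shows that \eqref{eq:dioph} fails on a set of measure $O(\nu^{c_0})$.

A \emph{potential} is a sequence of multiplication operators $g_k=\kappa v_k$, with real $v_k=v_{-k}\in\cV$, such that $\|g\|_1\le C_0$. Here $C_0$ is fixed and
\[
 \|g\|_\sigma=\sum_k e^{\sigma|k|^{1/4}}\|v_k\|_\cV.
\]
For $t\in\R$ define $T(t)=T(t,\omega,g)$ by
\[
 (T(t)u)_k=(A-t_k^2)u_k+\nu\sum_h g_hu_{k-h},\qquad t_k=t+k\cdot\omega.
\]
We call $t_k$ the \emph{energy} of the site $k$. Translation by $k$ conjugates $T(t)$ to $T(t_k)$, and the reflection $k\mapsto-k$ conjugates it to $T(-t)$. Unless stated otherwise, sequences carry the norm of $\ell^1(\Z^b;\cH)$. Let $\iota_k$ be the inclusion of $\cH$ at the site $k$.

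We say that $t$ is \emph{$(M,X)$-regular} if there is a linear map $R$ from $\cH$ to sequences supported in $\Lambda_M$, with values in $\operatorname{Dom}A$, such that
\[
 \|R\|\le X,\qquad \|T(t)R-\iota_0\|<1/100.
\]
We may take $R$ real. The condition is open in $(t,\omega,g)$, and it persists when $M$ or $X$ increases. If $t_k$ is regular, translation gives a map $R_k$ with $T(t)R_k\approx\iota_k$.

For a weight $\varphi$ put $\|u\|_\varphi=\sum e^{\varphi(k)}\|u_k\|$.

\begin{lemma}\label{lem:weight}
Let $M$ be large, let $R$ be supported in $k+\Lambda_M$, and let $\|R\|\le e^{M^{1/8}}$. Let $T$ have real or complex parameters, with $\|g\|_\sigma\le C_0$. Suppose that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|\varphi(k')-\varphi(k)|\le1$ on $k+\Lambda_{2M}$;
\item $\varphi(k'+h)-\varphi(k')\le\sigma|h|^{1/4}-\frac12M^{1/4}$ for $k'\in k+\Lambda_M$ and $|h|\ge M$.
\end{enumerate}
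Then $\|TR-\iota_k\|_\varphi\le e^{\varphi(k)}\bigl(3\|TR-\iota_k\|+\frac1{25}\bigr)$.
\end{lemma}
\begin{proof}
Use (i) on $k+\Lambda_{2M}$. Outside this box only the terms $\nu g_hR$ with $|h|\ge M$ occur. By (ii) they contribute at most $Ce^{\varphi(k)}e^{M^{1/8}-M^{1/4}/2}$.
\end{proof}

\subsection{Parameter-dependent potentials}\label{sec:family}
The Newton scheme will produce potentials $g^{[N]}(\zeta)$, for large $N$, with the following properties.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item The domain of $g^{[N]}$ decreases with $N$. It is a union of disjoint dyadic cubes of side at least $N^{-1/2}$.
\item On each cube, $g^{[N]}$ extends holomorphically to the complex $N^{-1/2}$-neighborhood, with $\|g^{[N]}\|_1+\|\partial_\zeta g^{[N]}\|_1\le C_0$.
\item For each fixed $p$ and all large $N$, we have $\|g^{[N']}-g^{[N]}\|_1\le\exp(-\log^pN)$ whenever $N'\ge N$.
\end{enumerate}
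In Sections~3 and~4 we fix such a family.

\section{Resonant clusters at high energy}

Let $\mu$ be a large power of two, and put
\[
 B=\mu^\delta,\qquad w=\mu^{-3/2}.
\]
We write $X\lessapprox Y$ for $X\le B^CY$, where $C$ depends only on $b$. The number $\delta>0$ is chosen last, so that each of the finitely many factors $B^C$ below is at most $\mu^{1/20}$.

Let $T_\mu(t)$ be the restriction of $T(t)$ to $\ell^2(\Lambda_{\mu^{2/3}};\cH)$. We say that $(\omega,g)$ has property $\sC(\mu)$ if
\[
 \mu\le|t|\le2\mu,\quad \|T_\mu(t)^{-1}\|\le X\le e^{B^{1/16}}
 \quad\Longrightarrow\quad t\text{ is }(\mu^{2/3},\mu^bX)\text{-regular}.
\]

\begin{proposition}\label{prop:high}
There are $\delta,\mu_0>0$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\mu_0\le\mu\le\nu^{-c_0}$, then $\sC(\mu)$ holds for every $\zeta$ and every potential.
\item If $\mu>\nu^{-c_0}$, there is a set $Z_\mu$ of measure at most $C\mu^{-\delta}$ such that $\sC(\mu)$ holds whenever $\zeta\notin Z_\mu$ is Diophantine and $\|g-g^{[\mu]}(\zeta)\|_1\le\mu^{-1}$.
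\end{enumerate}
\end{proposition}

By reflection it suffices to treat $t>0$. Until the last subsection we assume $\mu>\nu^{-c_0}$, so powers of $\log(\mu/\nu)$ are $\lessapprox1$.

\subsection{Marked pairs}
The time average $g_0$ of the potential moves the eigenvalues by more than the resolution we need, and it depends on $\zeta$. We therefore freeze it on small cubes. Divide the domain of $g^{[\mu]}$ into dyadic cubes $Q$ of side $\Delta\asymp\mu^{-1/2}/B$. Let $g_Q$ be the value of $g^{[\mu]}_0$ at the center of $Q$, and set
\[
 A_Q=A+\nu g_Q,\qquad D_Q(s)=\nu^{-1}|A_Q-s^2|,\qquad \sG(s)=(D_Q(s)+\mu^{-1/2})^{-1}.
\]
Let $(\chi_i)$ be a real orthonormal basis of $\cV$, and let $W_i$ be multiplication by $\kappa\chi_i$. Since $\cV$ embeds in $L^\infty$, we have $\sum_i\chi_i^2\le C$ almost everywhere. Hence
\begin{equation}\label{eq:HS}
 \sum_i\|W_i\phi\|^2\le C\|\phi\|^2 .
\end{equation}
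Define the symmetric function
\begin{equation}\label{eq:F}
 F_Q(s,s')=\sum_i\Tr\bigl(\sG(s)W_i\sG(s')W_i\bigr)+\mu^{-1}\Tr\sG(s)\,\Tr\sG(s').
\end{equation}
Expanding $v_h$ in the basis $(\chi_i)$ gives, for every potential,
\begin{equation}\label{eq:BS}
 \|\sG(s)^{1/2}g_h\sG(s')^{1/2}\|\le C_0F_Q(s,s')^{1/2}.
\end{equation}
Put $f_Q(s,x)=F_Q(s,s+x)$ if $s,s+x\in[\mu/4,8\mu]$, and $f_Q(s,x)=0$ otherwise.

\begin{lemma}\label{lem:majorant}
The function $F_Q$ changes by at most a constant factor when its arguments move by $\nu w$. There is a function $\bar f\ge0$, independent of $Q$, such that
\[
 \iint_{\R^2}\bar f\lessapprox\frac{\nu^2}{\mu},\qquad \iint_Sf_Q\lessapprox\iint_S\bar f
\]
for every square $S$ of side at least $\nu/\mu$.
\end{lemma}
\begin{proof}
Moving $s$ by $\nu w$ changes $D_Q(s)$ by $O(\mu^{-1/2})$, which gives the first statement.

Let $D(s)=\nu^{-1}|A-s^2|$. Define $\bar f$ as $f_Q$, with $(D+1)^{-1}$ in place of $\sG$ and $[\mu/8,16\mu]$ in place of $[\mu/4,8\mu]$. Since $\|A_Q-A\|\le C\nu$, we have $(D+1)^2\le C(D_Q+1)^2$. Operator monotonicity of the inverse and the square root gives $(D_Q+1)^{-1}\le C(D+1)^{-1}$. So for an interval $I$ of length comparable to $\nu/\mu$ and any $s_0\in I$,
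\[
 \frac1{|I|}\int_I\sG(s)\dd s\le C\log\mu\,(D_Q(s_0)+1)^{-1}\le C\log\mu\,(D(s_0)+1)^{-1}.
\]
The expression \eqref{eq:F} is bilinear and monotone in $\sG(s)$ and $\sG(s')$. This proves the last inequality for small squares, and then for larger ones by tiling.

Finally let $I_n=\int_{\mu/8}^{16\mu}(\nu^{-1}|\lambda_n-s^2|+1)^{-1}\dd s$. Then $I_n\lessapprox\nu/\mu$ for all $n$, and $I_n\le C\nu\mu/\lambda_n$ if $\lambda_n\ge10^3\mu^2$. By (A2), $\sum I_n\lessapprox\nu$. By \eqref{eq:HS},
\[
 \iint\bar f\le C\sup_nI_n\sum_nI_n+\mu^{-1}\Bigl(\sum_nI_n\Bigr)^2\lessapprox\nu^2/\mu.\qedhere
\]
\end{proof}

Fix $\zeta\in Q$ and $t\in\R$. A site $k$ is \emph{marked with direction $h$} if
\[
 0<|h|\le B,\qquad t_k,t_{k+h}\in[\mu/2,4\mu],\qquad F_Q(t_k,t_{k+h})\ge B^{-4b}.
\]
Its \emph{line} is $k+\R h$.

\subsection{Excluded configurations}
We remove four sets of parameters. The conditions obtained will hold for all $t$ simultaneously. We repeatedly use the following inequality, valid for $\Psi\ge0$ and $|v|\le B^C$:
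\begin{equation}\label{eq:average}
 \int_Q\Psi(\zeta)\dd\zeta\le\int_{Q^*}\frac1{2\eta}\int_{-\eta}^{\eta}\Psi(\zeta+yv)\dd y\dd\zeta,\qquad0<\eta\le\Delta.
\end{equation}
Here $Q^*$ is the concentric cube enlarged by a factor $B^C$. These cubes have overlap $\lessapprox1$.

Average $f_Q(s,h\cdot\omega)$ over $s$ at scale $\nu/\mu$, and over $\zeta$ in the direction $h/|h|_2^2$ at scale $1/\mu$. By Lemma~\ref{lem:majorant} this replaces $f_Q$ by a comparable average of $\bar f$. Hence
\[
 \sum_Q\int_Q\int f_Q(s,h\cdot\omega)\dd s\dd\zeta\lessapprox\nu^{-1}\iint\bar f\lessapprox\nu/\mu .
\]
By Markov's inequality, outside a set of measure $B^{-1}$ we have
\begin{equation}\label{eq:mass}
 \int f_Q(s,h\cdot\omega)\dd s\lessapprox\nu/\mu\qquad(0<|h|\le B).
\end{equation}
Since $F_Q$ varies slowly, this has the following consequence, with $n_*=B^C\mu^{1/2}$.
\begin{enumerate}
\item[(E1)] Any set of marked sites whose energies are pairwise more than $\nu w$ apart has fewer than $n_*$ elements.
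\end{enumerate}
Call a subspace \emph{simple} if it is spanned by at most two integer vectors of norm at most $2B$. There are $\lessapprox1$ simple subspaces. In each of them, the sum of $1/|q|$ over integer vectors with $0<|q|\le2Bn_*$ is $O(Bn_*)$. So the next condition removes measure $\lessapprox wn_*\lessapprox\mu^{-1}$.
\begin{enumerate}
\item[(E2)] $|q\cdot\omega|>\nu w$ for each integer vector $q$ in a simple subspace with $0<|q|\le2Bn_*$.
\end{enumerate}
In the next lemma, $h''$ is a primitive integer vector with $|h''|\le B$. The integer vectors $z,z'$ have norm at most $B^5$, and $j\in\Z$ satisfies $|j|\le B^5n_*$.

\begin{lemma}\label{lem:exclusion}
For Diophantine $\zeta$ satisfying \eqref{eq:mass}, outside a set of measure $\lessapprox\mu^{-1/2}$, the following hold for every $t$.
\begin{enumerate}
\item[\textup{(E3)}] Let $k$ and $k+q$ be marked with nonparallel directions $h,h'$, where $q=jh''+z$. Suppose that $h''\notin\Span(h,h')$ or that $h''\parallel h$. Then their lines meet.
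\item[\textup{(E4)}] If $k$, $k+z$ and $k+jh''+z'$ are marked with directions parallel to $h''$, then their lines are coplanar.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $\lessapprox1$ choices of the short vectors, so we fix them and sum only over $j$. If a forbidden configuration occurs for some $t$, the integral over $s$ of the corresponding product of functions $f_Q$ is $\gtrapprox\nu w=\nu\mu^{-3/2}$. It therefore suffices to show that these integrals, summed over $j$ and integrated over $\zeta$, are $\lessapprox\nu\mu^{-2}$.

\medskip\noindent\textit{Step 1: parallel lines.}
Here $h'',z,z'$ are linearly independent, and the integrand is
\[
 f_Q(s,h_1\cdot\omega)\,f_Q(s+z\cdot\omega,h_2\cdot\omega)\,f_Q\bigl(s+(jh''+z')\cdot\omega,h_3\cdot\omega\bigr),\qquad h_i\parallel h''.
\]
We retain only \eqref{eq:mass} for the $h_i$ and \eqref{eq:dioph} for $h''$. For fixed $Q$ these conditions depend only on $h''\cdot\omega$.

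Apply \eqref{eq:average} at scale $\Delta$, along two vectors orthogonal to $h''$ and dual to $z,z'$. By \eqref{eq:mass}, the average of the second factor is $\lessapprox(\nu\Delta)^{-1}\nu/\mu\lessapprox\mu^{-1/2}$. The same bound holds for the sum over $j$ of the averages of the third factor. Indeed, the intervals of averaging are disjoint, because $|h''\cdot\omega|>2\nu\Delta$. The first factor has integral $\lessapprox\nu/\mu$. The product is $\lessapprox\nu\mu^{-2}$, as required.

\medskip\noindent\textit{Step 2: skew lines, and removal of the dependence on $Q$.}
Now $h,h',q$ are linearly independent, and the integrand is
\[
 f_Q(s,h\cdot\omega)\,f_Q(s+q\cdot\omega,h'\cdot\omega).
\]
Let $d$ be the Euclidean distance from $q$ to $\Span(h,h')$. Since the vectors are integral, $d\gtrapprox1$. If $h''\notin\Span(h,h')$, then $d\gtrapprox1+|j|$. If $h''\parallel h$, then $d\lessapprox1$.

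Choose $v_1,v_2\in\Span(h,h',q)$ orthogonal to $h$ and dual to $q,h'$. Then
\[
 |v_1|_2=1/d,\qquad |v_2|_2=\frac{|h\wedge q|}{|h\wedge h'\wedge q|}\lessapprox1
\]
in both cases. Average along $v_1,v_2$ at scale $\Delta$. This leaves the first factor unchanged. By Lemma~\ref{lem:majorant}, it bounds the second factor by an average of $\bar f$ over a square of side $2\nu\Delta$.

Next average over $s$ at scale $\nu/\mu$, and along $h/|h|_2^2$ at scale $1/\mu$. This replaces the first factor by $\bar f$, which varies slowly at that scale. The arguments of the second factor move by $\lessapprox\nu(1+|q|)/\mu\lessapprox\nu\Delta$. Summing over $Q$, we are left with
\[
 \sum_j\iint\bar f(s,h\cdot\omega)\,\bar f_*(s+q\cdot\omega,h'\cdot\omega)\dd s\dd\zeta.
\]
Here $\bar f_*$ is the average of $\bar f$ over the centered square of side $B^C\nu\Delta$, and $\zeta$ lies in a bounded set. When $h''\parallel h$ we keep the restriction $|h''\cdot\omega|\ge\frac12\nu B^{-b-1}$, which survives these translations.

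\medskip\noindent\textit{Step 3: summation over the long displacement.}
Average once more, along $v_1$ at scale $d$ and along $v_2$ at scale $1/|v_2|_2$. The parameter $\zeta$ remains bounded, and the second factor becomes
\[
 \lessapprox\frac1{\nu^2d}\int_{|s'-s-q\cdot\omega|\le2\nu d}\int_\R\bar f(s',x')\dd x'\dd s'.
\]
We claim that the sum over $j$ is $\lessapprox\nu^{-2}\iint\bar f\lessapprox\mu^{-1}$. If $h''\notin\Span(h,h')$, this follows from $\sum_j1/d\lessapprox1$. If $h''\parallel h$, the intervals of integration have length $\lessapprox\nu$ and spacing $\gtrapprox\nu$, so their overlap is $\lessapprox1$. The first factor has integral $\lessapprox\nu/\mu$ in $(s,\zeta)$. This gives $\nu\mu^{-2}$.
\end{proof}

Let $Z_\mu$ be the union of the removed sets.

\subsection{Chains are planar}
Join two marked sites when their distance is at most $2B$.

\begin{lemma}\label{lem:planar}
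Let $\zeta\notin Z_\mu$ be Diophantine. For every $t$, each connected component of marked sites has fewer than $n_*$ elements.
\end{lemma}
\begin{proof}
Assign one direction to each marked site. If two joined sites have nonparallel lines, these lines meet, by (E3) with $j=0$. By Cramer's rule the intersection lies within $B^4$ of both sites.

A \emph{run} is a finite sequence of marked sites having the same line, with steps at most $2B^4$. By \eqref{eq:dioph}, distinct sites on this line have energies more than $\nu w$ apart. By (E1), the diameter of a run is at most $2B^4n_*$.

A \emph{chain} is a sequence of runs, on lines $\cL_1,\dots,\cL_p$, subject to the following condition on the last site of each run and the first site of the next. If the two lines are parallel, these sites are within $2B$ of each other. Otherwise the lines meet, and both sites are within $B^4$ of the intersection.

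Any two sites $k,k'$ of a component are the endpoints of a chain of one-point runs. Choose a chain from $k$ to $k'$ with $p$ minimal. Consecutive lines are then distinct, since otherwise their runs could be merged.

We claim that $\cL_{i-1},\cL_i,\cL_{i+1}$ are coplanar. The displacement from the end of run $i-1$ to the start of run $i+1$ has the form $jh''+z$, with $h''$ parallel to $\cL_i$. There are four cases.
\begin{itemize}
\item If all three lines are parallel, use (E4).
\item If only the outer lines are parallel, then $\cL_i$ meets both, and the claim follows.
\item Suppose that $\cL_i$ is parallel to exactly one outer line, say $\cL_{i-1}$. By (E3), $\cL_{i+1}$ meets $\cL_{i-1}$. It also meets $\cL_i$, so it lies in the plane of these two distinct parallel lines.
\item Suppose that no two lines are parallel. Then $\cL_i$ meets both outer lines. If the three directions are linearly dependent, the lines are coplanar. Otherwise the outer lines meet by (E3), so the three lines pass through one point. The end of run $i-1$ and the start of run $i+1$ lie within $B^4$ of that point. We can then delete run $i$, contrary to minimality.
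\end{itemize}
Two consecutive lines determine their plane, so the whole chain lies in one plane. Hence $k'-k$ belongs to a simple subspace.

If a component had at least $n_*$ sites, it would contain a connected subset of $\lceil n_*\rceil$ sites, with diameter at most $2Bn_*$. By (E2) their energies would be pairwise more than $\nu w$ apart. This contradicts (E1).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:high}}
In case (a), define $\sG$ and $F_Q$ with $g_Q=g_0$. For $0<|h|\le B$, Lemma~\ref{lem:isolated}(b) shows that one of two energies $t_k,t_{k+h}\in[\mu/2,4\mu]$ is at distance at least $\nu^{1/2}$ from $\Sigma$. At that energy $\|\sG\|\le C\nu^{1/2}$ and $\Tr\sG\le C\mu\nu^{1/2}$. At the other, $\Tr\sG\le C\mu^{3/2}$. Thus $F_Q\le C\nu^{1/2}\mu^{3/2}<B^{-4b}$, and no site is marked. So the conclusion of Lemma~\ref{lem:planar} holds in both cases, and in both $\|g_0-g_Q\|\le C\mu^{-1/2}/B$.

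\medskip\noindent\textit{Step 1: the cluster of the origin.}
Let $t\in[\mu,2\mu]$ and $\Lambda=\Lambda_{\mu^{2/3}}$. A site of $\Lambda$ is \emph{singular} if $D_Q(t_k)$ has an eigenvalue below $\mu^{-1/2}$. It is \emph{bad} if it is singular or marked. By the second term in \eqref{eq:F}, two distinct singular sites within distance $B$ are both marked.

In a path of distinct bad sites with steps at most $B$, one of any two consecutive sites is therefore marked. By Lemma~\ref{lem:planar} the path has diameter $\lessapprox\mu^{1/2}$. Let $\mathcal K$ consist of $0$ and all sites reachable from $0$ by such steps through bad sites. Its diameter is $\lessapprox\mu^{1/2}$. The set $\{0<\dist(k,\mathcal K)\le B\}$ lies in $\Lambda$ and contains no bad site.

\medskip\noindent\textit{Step 2: decay around the cluster.}
Let $\|x\|\le1$ and $u=T_\mu(t)^{-1}\iota_0x$, extended by zero. Put $y_k=\|\sG(t_k)^{-1/2}u_k\|$. At a nonsingular site $k\ne0$ we have
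\[
 \nu^{-1}(A_Q-t_k^2)u_k=-(g_0-g_Q)u_k-\sum_{h\ne0}g_hu_{k-h},\qquad \sG(t_k)^{-1}\le2D_Q(t_k).
\]
Since $\|\sG\|\le\mu^{1/2}$, this gives $y_k\le C\mu^{1/4}X$. If $k$ is not bad, we use \eqref{eq:BS} for $|h|\le\sqrt B$ and the decay of $g_h$ for larger $h$. This gives
\[
 y_k\le\tfrac12\max_{|h|\le\sqrt B}y_{k+h}+C\mu^{1/4}Xe^{-B^{1/8}}.
\]
Iterating $\lfloor\sqrt B/4\rfloor$ times, we obtain
\[
 \|u_k\|\le C\mu^{1/2}Xe^{-B^{1/8}}\qquad\text{if } B/3\le\dist(k,\mathcal K)\le2B/3.
\]

\medskip\noindent\textit{Step 3: truncation.}
Let $\Omega=\{\dist(k,\mathcal K)\le B/2\}$ and $Rx=1_\Omega u$. Then $\|R\|\le\mu^bX$ in $\ell^1$. The error $T(t)Rx-\iota_0x$ consists of the terms $\pm\nu g_hu_k$ for which exactly one of $k,k+h$ lies in $\Omega$. In each such term, either $|h|\ge B/6$ or Step~2 applies to $u_k$. The error is therefore at most $\mu^CXe^{-B^{1/8}}<1/100$. \qed

\section{Multiscale analysis}
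Fix
\[
 K=100(b+3),\qquad\alpha=\frac1{8K^2},\qquad\gamma=\frac{\alpha\delta}{100}.
\]

\subsection{Eigenvalue variation}
Let $\mu\le|t|\le2\mu$, and let $E_i(t,\zeta)$ be the ordered eigenvalues of $T_\mu(t)$. All energies in the box have the sign of $t$. Min--max and (A2) give three facts.
\begin{enumerate}[label=\textup{(V\arabic*)}]
\item Only the first $C\mu^{b+1}$ eigenvalues can be less than $1$.
\item Each $E_i$ decreases in $|t|$ at rate at least $\mu$.
\item For the potential $g^{[N]}(\zeta)$, each $E_i$ is Lipschitz in $\zeta$ on each cube, with constant $C\nu\mu^{5/3}$.
\end{enumerate}
Let $\Theta$ be a power of two. Call $t$ \emph{$\Theta$-resonant} if $\|T_\mu(t)^{-1}\|>e^{\log^2\Theta}$, where $\mu\le|t|<2\mu$. Property $\sD(\Theta)$ means that there are no two $\Theta$-resonant numbers $t$ and $t'=t+q\cdot\omega$ with
\[
 \Theta\le|t|\le\Theta^{K+1},\qquad|t'|\ge\Theta^{2K},\qquad|q|\le2\Theta^{2K^2}.
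\]

\begin{lemma}\label{lem:double}
For $\Theta\ge\nu^{-c_0\alpha}$ there is a set $Z'_\Theta$ of measure at most $\Theta^{-1}$ such that $\sD(\Theta)$ holds whenever $\zeta\notin Z'_\Theta$ and $\|g-g^{[\Theta]}(\zeta)\|_1\le e^{-\log^3\Theta}$.
\end{lemma}
\begin{proof}
Let $\eta=2e^{-\log^2\Theta}$. Failure of $\sD(\Theta)$ gives eigenvalues of modulus at most $\eta$, at $t$ and at $t'$, for the potential $g^{[\Theta]}(\zeta)$. Fix $q$, the signs and dyadic scales $\mu<\mu'$ of $t,t'$, and the two eigenvalue indices. By (V1) there are $\Theta^C$ choices. Note that $|q|\ge c\mu'$.

Move $\zeta$ inside one cube, along a coordinate with $|q_a|=|q|$. Suppose that two points at distance $y$ both have this double resonance. By (V2) and (V3), the corresponding values of $t$, and those of $t'$, differ by at most $C\nu\mu'^{2/3}y+2\eta$. The values of $t'-t$ differ by $\nu|q|y$. Hence $y\le C\eta/\nu$. The total measure is at most $\Theta^C\eta/\nu\le\Theta^{-1}$.
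\end{proof}

We say that $(\omega,g)$ is \emph{good up to $N_*$} if \eqref{eq:dioph} holds, $\sC(\mu)$ holds for $\mu_0\le\mu\le N_*$, and $\sD(\Theta)$ holds for $\nu^{-c_0\alpha}\le\Theta\le N_*$. We call $\zeta$ \emph{admissible} if it is Diophantine and lies in no $Z_\mu$ or $Z'_\Theta$. By (P1) and (P3), if $\zeta$ is admissible and in the domain of $g^{[N]}$, then $(\omega,g^{[N]}(\zeta))$ is good up to $N$.

\subsection{A Cartan estimate}
We use the following consequence of Jensen's formula and Harnack's inequality; see \cite[Lecture~11]{Levin}. Let $\phi$ be holomorphic on $|s|\le8r$, and let $H,P\ge1$. Suppose that $\log|\phi|\le H$, and that $\log|\phi(s_0)|\ge-H$ for some $|s_0|\le r$. Then $\log|\phi|\ge-CHP$ on $|s|\le r$, outside at most $CH$ disks of radius $re^{-P}$.

\begin{lemma}\label{lem:cartan}
Let $N$ be large, $P=N^{1/100}$, $|t_0|\le N$ and $r\le1$. Let $T_s=T(t_0+s,\omega(s),g(s))$, where $\omega(s)$ and $g(s)$ are holomorphic on $|s|\le8r$, $\omega(s)$ is bounded, and $\|g(s)\|_1\le C_0$.

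Let $E\subset\Lambda_N$ have at most $P$ sites, whose energies have modulus at most $P$ on this disk. Suppose that each $k\in\Lambda_N$ has a map $R_k$, supported in $k+\Lambda_{N^{0.7}}$, with $\|R_k\|\le e^P$ and
\[
 \|T_sR_k-\iota_k\|\le1/50\qquad
 \begin{cases}\text{for all }s,&k\notin E,\\ \text{for }s=s_0,&k\in E,\end{cases}
\]
where $s_0\in[-r,r]$ is fixed. Then for $s\in[-r,r]$ outside $CP^3$ intervals of length $2re^{-P}$, the number $t_0+s$ is $(2N,e^{N^{1/20}})$-regular for $(\omega(s),g(s))$.
\end{lemma}
\begin{proof}
Use the weight $\varphi(k)=\frac14N^{-3/4}\min(|k|,N)$. It satisfies the hypotheses of Lemma~\ref{lem:weight} with $M=N^{0.7}$ and $\sigma=1$.

Let $\cP$ project onto the modes with $\lambda_n\le2P^2$ at the sites of $E$. Its rank $d$ is at most $CP^2$. On the remaining modes at these sites, replace $R_k$ by the inverse of the diagonal part of $T_s$; the error is then $O(\nu)$. Assemble the maps into an operator $\mathbf R$ on sequences supported in $\Lambda=\Lambda_N$, and write $T_s\mathbf R=1+\mathcal E(s)$. In the weighted norm,
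\[
 \|\mathcal E(s)(1-\cP)\|\le\tfrac18,\qquad\|\mathcal E(s_0)\|\le\tfrac18,\qquad\|\mathcal E(s)\|\le CN^2e^P.
\]
Factor $1+1_\Lambda\mathcal E=(1+\mathcal E_1)(1+\mathcal E_2)$, where
\[
 \mathcal E_1=1_\Lambda\mathcal E(1-\cP),\qquad\mathcal E_2=(1+\mathcal E_1)^{-1}1_\Lambda\mathcal E\cP.
\]
It suffices to invert the $d\times d$ matrix $Y(s)=1+\cP\mathcal E_2\cP$. It is holomorphic, with $\|Y\|\le e^{2P}$ and $\|Y(s_0)-1\|\le1/7$. Apply Cartan's estimate to $\det Y$ with $H=CP^3$. Outside the stated intervals, $|\det Y|\ge e^{-CP^4}$. By the Cayley--Hamilton theorem, $\|Y^{-1}\|\le e^{CP^4}$, and a bound of the same form holds for $(1+1_\Lambda\mathcal E)^{-1}$.

Put $R=\mathbf R(1+1_\Lambda\mathcal E)^{-1}\iota_0$. It is supported in $\Lambda_{2N}$, and its norm is at most $e^{CP^4}\le e^{N^{1/20}}$. The error $T_sR-\iota_0$ is supported outside $\Lambda$, where $\varphi=\frac14N^{1/4}$. Its unweighted norm is thus at most $e^{CP^4-N^{1/4}/4}$.
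\end{proof}

\subsection{Induction on scales}
For $M\ge M_*=(\log\nu^{-1})^{200}$ put
\[
 M_1=M^{\gamma/2},\qquad M_0=M_1^{\gamma/2},\qquad
 r=\begin{cases}\nu M^3,&M\le\nu^{-c_0},\\ e^{-M_0},&M>\nu^{-c_0}.\end{cases}
\]

\begin{proposition}\label{prop:multiscale}
Let $(\omega,g)$ be good up to $N_*$, and let $M_*\le M\le N_*$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $|t_0|\le2M^\alpha$. Let $\omega(s),g(s)$ be holomorphic on $|s|\le8r$, with $\|g(s)\|_1\le C_0$ and
\begin{equation}\label{eq:slow}
 |\omega(s)-\omega|+\nu\|g(s)-g\|_1\le Cre^{-M_1}.
\end{equation}
Then for $s\in[-r,r]$ outside $M^{1/20}$ intervals of length $re^{-M^\gamma}$, the number $t_0+s$ is $(M,e^{M^{1/10}})$-regular for $(\omega(s),g(s))$.
\item Let $M\le\Theta\le\min(N_*,e^{M^\gamma})$. All $t\in[-\Theta,\Theta]$ outside $\Theta^{b+2}$ intervals of length $e^{-M^\gamma}$ are $(\Theta,e^{M^{1/10}})$-regular for $(\omega,g)$.
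\end{enumerate}
\end{proposition}
\begin{proof}
We prove both statements by induction on $M$. On sequences supported in $\Lambda_M$, condition \eqref{eq:slow} gives
\begin{equation}\label{eq:close}
 \|T_s-T(t_0+s)\|\le CM^2re^{-M_1},\qquad\|T_s-T(t_0)\|\le CM^2r.
\end{equation}
Below, $t_k=t_0+k\cdot\omega$.

\medskip\noindent\textit{Step 1: part \textup{(a)} for $M\le\nu^{-c_0}$.}
Let $N=\lfloor M/2\rfloor$, and let $E$ be the set of $k\in\Lambda_N$ with $\dist(t_k,\Sigma)<\nu^{1/2}$. For $k\notin E$ take $R_k=\iota_k(A-t_k^2)^{-1}$. Its error is small for all $s$, because $M^2r\ll\nu^{1/2}$. If $0\notin E$, this proves (a).

Otherwise $E\subset\Lambda_2$ by Lemma~\ref{lem:isolated}(b). Only $O(M^\alpha)$ points of $\Sigma$ lie near the energies of these sites. So we can choose $s_0\in[-r,r]$ with $\dist(t_k+s_0,\Sigma)\ge r/M$ for all $k\in E$. For these sites take $R_k=\iota_k(A-(t_k+s_0)^2)^{-1}$. By \eqref{eq:close}, the error at $s_0$ is at most $CM^{-2}+CM^3e^{-M_1}$. All the maps have norm at most $\nu^{-1}\le e^{P}$, since $M\ge M_*$. Lemma~\ref{lem:cartan} gives (a).

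\medskip\noindent\textit{Step 2: part \textup{(a)} for $M>\nu^{-c_0}$.}
Now $M_*\le M_0<M_1$, so (b) is available at these two scales. Let $\Theta_1\in[4M^\alpha,8M^\alpha)$ be a power of two, and let $\Theta_2=\Theta_1^{2K}$. By $\sD(\Theta_1)$, one of the choices $\Theta\in\{\Theta_1,\Theta_2\}$ has the following property. With $N=\Theta^K$, no site of $\Lambda_N$ with $|t_k|\ge\Theta$ has a $\Theta_1$-resonant energy. Note that $N\le CM^{1/4}$ and $P=\Theta^{b+3}$.

By $\sC(\mu)$, each energy with $|t_k|\ge\Theta$ is $(N^{0.7},M^Ce^{\log^2\Theta_1})$-regular. To the other sites apply (b) at scale $M_0$ on $[-2\Theta,2\Theta]$. Let $E$ be the set of those whose energies lie in the exceptional intervals. By \eqref{eq:dioph}, distinct energies in $\Lambda_N$ differ by at least $M^{-C}>e^{-M_0^\gamma}$. Each interval thus contains at most one of them, and $|E|\le P$.

For $k\notin E$ we have obtained maps $R_k$ of norm at most $e^{M_0^{1/10}}$. Since $r=e^{-M_0}$, their errors stay below $1/50$ for all $s$, by \eqref{eq:close}.

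Next apply (b) at scale $M_1$. The set of $s$ for which some $t_k+s$, $k\in E$, is exceptional has measure at most $P^2e^{-M_0^2}<r$. Choose $s_0\in[-r,r]$ outside this set. The resulting maps have norm at most $e^{M_1^{1/10}}\le e^P$. By the first bound in \eqref{eq:close}, their errors for $T_{s_0}$ are below $1/50$. Lemma~\ref{lem:cartan} gives (a).

\medskip\noindent\textit{Step 3: part \textup{(b)}.}
Suppose first that $M^\alpha\le|t|\le\Theta$. By (V1) and (V2), we have $\|T_\mu(t)^{-1}\|\le e^{M^\gamma}$ outside $C\Theta^{b+1}$ intervals of length $e^{-M^\gamma}$. Our choice of $\gamma$ gives $M^\gamma\le\mu^{\delta/16}$, so $\sC(\mu)$ applies.

Suppose now that $|t|\le M^\alpha$. If $M\le\nu^{-c_0}$, the diagonal inverse shows that $t$ is regular when $\dist(t,\Sigma)\ge r$. If $M>\nu^{-c_0}$, use (b) at scale $M_1$ on $[-M^\alpha,M^\alpha]$. In either case the remaining $t$ lie in at most $CM^{\alpha(b+2)}$ intervals of length $2r$. Apply (a) to each of them, with $\omega(s)$ and $g(s)$ constant. Fewer than $M$ intervals remain.
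\end{proof}

\subsection{Regularity of the numbers $k\cdot\omega$}
Fix $C_1\ge1$ with $|k\cdot\omega|\le C_1|k|$ for all $k$.

\begin{proposition}\label{prop:sites}
For $|k|>\nu^{-c_0}$ there is a set $Z''_k$ of measure at most $|k|^{-b-1}$ with the following property. If $\zeta\notin Z_k''$ is admissible and lies in the domain of $g^{[C_1|k|]}$, then $k\cdot\omega$ is
\begin{equation}\label{eq:siteregular}
 \bigl(|k|^{0.7},\exp(\log^{1/\gamma}|k|)\bigr)\text{-regular for }g^{[C_1|k|]}(\zeta).
\end{equation}
\end{proposition}
\begin{proof}
Put $M=(\log|k|)^{2/\gamma}\ge M_*$. Then $M^\gamma=\log^2|k|$ and $e^{M_1}=|k|$. Move $\zeta$ inside one cube, along a coordinate with $|k_a|=|k|$. The number $t=k\cdot\omega$ moves at speed $\nu|k|$.

Consider first the points with $|t|\ge M^\alpha$, and a dyadic scale $\mu\le|t|<2\mu$. Since $|k|\ge c\mu$, (V2) and (V3) show that each $E_i$ is monotone with speed at least $\nu\mu|k|/2$ on each half of this range. So $\|T_\mu(t)^{-1}\|\le e^{M^\gamma}$ outside a set of relative length $|k|^C\nu^{-1}e^{-\log^2|k|}$. Property $\sC(\mu)$ then gives \eqref{eq:siteregular}.

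Next let $\zeta_0$ be admissible with $|t|\le M^\alpha$, and put $\zeta(s)=\zeta_0+s\mathbf e_a/(\nu k_a)$. In both cases in the definition of $r$, the ratio $r/\nu$ is at most a power of $\log|k|$. Hence $\zeta(s)$ stays in the neighborhood in (P2) for $|s|\le8r$. Condition \eqref{eq:slow} holds, because $|k|^{-1}=e^{-M_1}$. By Proposition~\ref{prop:multiscale}(a), \eqref{eq:siteregular} fails on at most a fraction $M^{1/20}e^{-\log^2|k|}$ of the interval $|s|\le r$. Such intervals cover the remaining admissible points, and we can choose a subcover with bounded overlap.

Since $\nu^{-1}\le|k|^{1/c_0}$, Fubini's theorem gives the measure bound.
\end{proof}

\section{KAM construction}

\subsection{The first approximation}
Put $u=\sqrt\nu\,U(\omega t)$ and $f_\nu(U)=\nu^{-3/2}f(\sqrt\nu\,U)=U^3+O(\nu)$. We seek an even function $U$ on $\T^b$ such that
\[
 \cF(U)=\sD_\omega U+\nu\kappa f_\nu(U)=0,\qquad(\sD_\omega U)_k=(A-(k\cdot\omega)^2)U_k.
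\]
The derivative of $\cF$ is $T(0,\omega,g)$ with $g=\kappa f_\nu'(U)$. We write $|\cdot|_\sigma$ and $\|\cdot\|_\sigma$ for the $\ell^1$ norms with weight $e^{\sigma|k|^{1/4}}$ and values in $\cH$ and $\operatorname{Dom}A$, respectively. By (A1), the same weighted space with values in $\cV$ is an algebra. So $f_\nu$ is analytic on its bounded sets when $\nu$ is small.

For $\zeta$ near $Z$ put
\[
 p_a=\bigl(2(A_J^{-1}\zeta)_a/\mu_{j_a}\bigr)^{1/2},\qquad U^\circ=\sum_ap_a\cos\theta_a\,\phi_{j_a}.
\]
Let $\sP$ be the orthogonal projection onto the span of the functions $\cos\theta_a\,\phi_{j_a}$. The $a$th component of $\sP\kappa(U^\circ)^3$ is
\[
 \tfrac34p_a\sum_cG_{ac}p_c^2=2\mu_{j_a}\zeta_ap_a.
\]
Thus $\sD_\omega U^\circ+\nu\sP\kappa(U^\circ)^3=O(\nu^2)$. By (NR), $\sD_\omega^{-1}(1-\sP)$ is uniformly bounded on even sequences supported in $\Lambda_3$. It follows that
\[
 U^{\rm in}=U^\circ-\nu\sD_\omega^{-1}(1-\sP)\kappa(U^\circ)^3
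\]
satisfies $|\cF(U^{\rm in})|_2\le C\nu^2$.

We next treat the low sites of the linearized operator. Let $1\le\sigma\le2$, let $\|U-U^\circ\|_\sigma\le C\nu^{1/2}$, and let $T$ be the derivative of $\cF$ at $U$. On the range of $\sP$,
\[
 \sP T=\nu\mathsf M+O(\nu^{3/2}),\qquad\mathsf M=\tfrac32\diag(p)\,G\diag(p).
\]
The matrix $\mathsf M$ is invertible by (TW). For even sequences supported in $\{|k|\le\nu^{-c_0}\}$ define
\begin{equation}\label{eq:low}
 \mathbf R=\sD_\omega^{-1}(1-\sP)+\bigl(\nu^{-1}-3\sD_\omega^{-1}(1-\sP)\kappa(U^\circ)^2\bigr)\mathsf M^{-1}\sP.
\end{equation}
By Lemma~\ref{lem:isolated}(a), $\mathbf R$ has norm at most $C/\nu$ and $T\mathbf R=1+O(\nu^{1/2})$, in the norm $|\cdot|_\sigma$.

\subsection{The Newton scheme}
Fix an integer $p_*>1+1/\gamma$ and put
\[
 N_j=2^j,\quad\sigma_j=1+\frac1j,\quad\rho_j=2^{-j^{p_*}},\quad X_j=\exp(j^{1/\gamma}),\quad\epsilon_j=\nu^{3/2}e^{-N_j^{1/8}}.
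\]
Let $j_0$ be a large constant. For $j\ge j_0$ we construct a family $\mathcal Q_j$ of half-open dyadic cubes of side $\rho_j$. On each cube we construct an even trigonometric polynomial $U^{(j)}$, real for real $\zeta$ and holomorphic on the complex $2\rho_j$-neighborhood. These functions will satisfy
\begin{equation}\label{eq:induction}
 |\cF(U^{(j)})|_{\sigma_j}\le\epsilon_j,\qquad\|U^{(j+1)}-U^{(j)}\|_{\sigma_j}\le CN_j^2X_j\nu^{-1}\epsilon_j.
\end{equation}
Start with $U^{(j_0)}=U^{\rm in}$ on all cubes meeting $Z$.

Summing \eqref{eq:induction} and using Cauchy's estimate gives two bounds. We have $\|U^{(j)}-U^\circ\|_{\sigma_j}\le C\nu^{1/2}$, and $\partial_\zeta U^{(j)}$ is uniformly bounded on the $\rho_j$-neighborhood of each cube.

Put $g^{(j)}=\kappa f_\nu'(U^{(j)})$. Define $g^{[N]}=g^{(i)}$, where $i$ is the largest index with $\rho_i\ge N^{-1/2}$. Properties (P1) and (P2) hold with a suitable $C_0$. Property (P3) holds because $i\asymp(\log N)^{1/p_*}$, so that $N_i^{1/8}$ exceeds every power of $\log N$.

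Suppose that $U^{(j)}$ has been constructed. For $|k|\le N_j$ the potential $g^{[C_1|k|]}$ is already defined. Let $\mathcal Q_{j+1}$ consist of those subcubes of side $\rho_{j+1}$ that contain a point $\zeta'$ at which \eqref{eq:siteregular} holds for all $\nu^{-c_0}<|k|\le N_j$.

On such a subcube take the real maps $R_k$ given at $\zeta'$, with $R_{-k}$ the reflection of $R_k$. Let $T$ be the derivative of $\cF$ at $U^{(j)}$. By (P3), and since $N_j^2X_j\rho_{j+1}\ll1$, we have $\|TR_k-\iota_k\|\le1/50$ on the complex $2\rho_{j+1}$-neighborhood of the subcube.

Apply Lemma~\ref{lem:weight} with $\varphi(k)=\sigma_j|k|^{1/4}$ and $M=|k|^{0.7}$. Condition (i) holds since $0.7<3/4$. Condition (ii) follows from
\[
 (x+y)^{1/4}\le x^{1/4}+y^{1/4}-\tfrac12\min(x,y)^{1/4}.
\]
Together with \eqref{eq:low}, we obtain a holomorphic operator $\mathbf R$ on even sequences supported in $\Lambda=\Lambda_{N_j}$. It preserves evenness, and in the norm $|\cdot|_{\sigma_j}$ it satisfies
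\[
 T\mathbf R=1+\mathcal E,\qquad\|\mathcal E\|\le\tfrac14,\qquad\|\mathbf R\|\le C\nu^{-1}X_j.
\]
Put $F=\cF(U^{(j)})$ and
\[
 U^{(j+1)}=U^{(j)}+H,\qquad H=-\mathbf R(1+1_\Lambda\mathcal E)^{-1}1_\Lambda F.
\]
The sequence $H$ is supported in $\Lambda_{2N_j}$, and $(AH)_k=(TH)_k+(k\cdot\omega)^2H_k-\nu(gH)_k$. This gives the second bound in \eqref{eq:induction}.

The linear error $F+TH$ is supported outside $\Lambda$, and $|F+TH|_{\sigma_j}\le2\epsilon_j$. Adding the quadratic error, we find
\[
 |\cF(U^{(j+1)})|_{\sigma_{j+1}}\le2\epsilon_je^{-(\sigma_j-\sigma_{j+1})N_j^{1/4}}+C\nu^{-1}N_j^4X_j^2\epsilon_j^2\le\epsilon_{j+1}.
\]
The last inequality holds when $j_0$ is large and $\nu$ is then chosen small. This completes the induction.

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Sections~3 and~4 to the family $g^{[N]}$ just constructed. Let $Z^*$ be the set of admissible $\zeta\in Z$ that lie in no $Z''_k$. By \eqref{eq:dioph}, Proposition~\ref{prop:high}, Lemma~\ref{lem:double} and Proposition~\ref{prop:sites},
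\[
 |Z\setminus Z^*|\le C\nu^\beta,\qquad\beta=c_0\min(\alpha,\delta).
\]
Suppose that $\zeta\in Z^*$ lies in a cube of $\mathcal Q_j$. By Proposition~\ref{prop:sites}, it can serve as the point $\zeta'$ for its subcube. Hence it lies in a cube of every generation.

By \eqref{eq:induction}, the functions $U^{(j)}$ converge in $\|\cdot\|_1$ to a real even solution $U$ of $\cF(U)=0$, with $\|U-U^\circ\|_1\le C\nu^{1/2}$. Put $\mathcal U=\sqrt\nu\,U$ and $\xi=\nu A_J^{-1}\zeta$. This gives the stated frequency and the bound on the remainder.

After division by $\sqrt\nu$, the map $\theta\mapsto(\mathcal U,\omega\cdot\partial_\theta\mathcal U)$ is $C^1$-close in $\cV\times\cH$ to the embedding of a linear torus. It is therefore an embedding, and its image is invariant.

Finally, by inner regularity choose a compact perfect subset of $\nu A_J^{-1}Z^*$, losing relative measure at most $\nu^\beta$. It is nowhere dense by \eqref{eq:dioph} when $b\ge2$; when $b=1$ we first remove a countable dense set. This is the set $\Pi_\nu^*$.
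\end{proof}

\end{document}
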